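\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\U}{\dot{\mathcal U}}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Y}{\mathcal Y}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\N}{\mathcal N}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\SB}{\mathrm{SBim}}
\newcommand{\Com}{\mathrm{Com}}
\newcommand{\hCom}{\widehat{\mathrm{Com}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
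\DeclareMathOperator{\capf}{cap}
\DeclareMathOperator{\cupf}{cup}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}
\title{A categorification of the universal $sl(2)$ knot invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every framed knot we attach a complex over categorified quantum $sl(2)$ whose Euler characteristic is the idempotented version of the universal quantum invariant. The complex commutes naturally with all 1-morphisms and is multiplicative under connected sum. For the unknot with framing one it is the categorified inverse ribbon element.
\end{abstract}
\maketitle

\section{Introduction}

Lauda's 2-category $\U$ \cite{Lau1,KLMS} categorifies the idempotented quantum group of $\mathfrak{sl}_2$. Its objects are the weights $n\in\Z$, and its 1-morphisms are built from $\E\one_n$ and $\F\one_n$. Up to shift, the indecomposable 1-morphisms from $n$ to itself are
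\[
\Y_{n,k}=\F^{(k)}\E^{(k)}\one_n\quad(n\ge0),\qquad \Y_{n,k}=\E^{(k)}\F^{(k)}\one_n\quad(n<0),\qquad k\ge 0 .
\]

Lawrence's universal invariant ${\rm j}_K$ of a framed oriented knot $K$ is a central element of the $h$-adic quantum group \cite{Law,Hab}. It acts on the $(m+1)$-dimensional irreducible module $V_m$ by the reduced colored Jones polynomial, so it encodes all colors at once. Its idempotented version is an infinite sum
\begin{equation}\label{expansion}
{\rm j}_K1_n=\sum_{k\ge0}c_{n,k}(K)\,[\Y_{n,k}] .
\end{equation}
In our conventions the unknot with framing $+1$ gives the inverse ribbon element ${\rm r}^{-1}$, which acts on $V_m$ by $q^{m^2/2+m}$.

The colored Jones polynomials have been categorified one color at a time \cite{Kho,CK,FSS,Web1}. Beliakova and Habiro \cite{BH} proposed to categorify ${\rm j}_K$ itself, as a central complex over $\U$. As a first step they lifted ${\rm r}^{\pm1}$ to bicomplexes and showed that these are invertible and commute with $\E$ and $\F$ up to homotopy. Hogancamp, Rose and Wedrich \cite{HRW} identified the lift of ${\rm r}^{-1}$, in integrable quotients, with the square of the Rickard complex $\Theta$ of \cite{CR}. The Casimir element was lifted in \cite{BKL}. As far as we know, ${\rm j}_K$ has not been lifted for any non-trivial knot. In this paper we lift it for all knots.

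Since \eqref{expansion} is infinite, a completion is needed. We use the one that appears in \cite{BH}. The 2-category $\U$ is the inverse limit of the flag 2-categories $\U_N$ \cite{BL}, and we put
\[
\hCom(\U)=\varprojlim\Com^b(\U_N),
\]
where $\Com^b$ is the bounded homotopy category. In an object of $\hCom(\U)(n,n)$, each $\Y_{n,k}$ occurs with a well-defined finite-dimensional bigraded multiplicity space (Section \ref{flag}). Hence the object has an Euler characteristic of the form \eqref{expansion}. We prove the following.

\begin{theorem}\label{main}
Every framed oriented knot $K$ determines, up to isomorphism, objects $J_K\one_n\in\hCom(\U)(n,n)$ for $n\in\Z$, with the following properties.

\smallskip
{\rm (Euler characteristic)} If $f$ is the framing of $K$, then the Euler characteristic of $J_K\one_n$ is $(-1)^{nf}\,{\rm j}_K1_n$.

\smallskip
{\rm (Centrality)} There are isomorphisms
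\[
\kappa_u\colon uJ_K\one_n\longrightarrow J_Ku\one_n
\]
for all 1-morphisms $u$ of $\U$. They are natural with respect to all 2-morphisms of $\U$ and satisfy $\kappa_{uu'}=(\kappa_uu')\circ(u\kappa_{u'})$.

\smallskip
{\rm (Multiplicativity)} $J_{K\#K'}\one_n\cong J_KJ_{K'}\one_n$, and the $0$-framed unknot gives $\one_n$.

\smallskip
{\rm (Framing)} The unknot with framing $+1$ gives $\Theta^2\one_n$, up to an overall shift.
\end{theorem}

We call a family $\kappa$ as above a \emph{half-braiding}. By \cite{HRW}, the last part says that the complex of Beliakova and Habiro is the value of $J$ on the framed unknot.

Let $H_{n,k}(K)$ be the multiplicity space of $\Y_{n,k}$ in $J_K\one_n$. These are finite-dimensional bigraded knot invariants which categorify the coefficients in \eqref{expansion}. In particular, $H_m(K):=H_{m,0}(K)$ categorifies the $m$th reduced colored Jones polynomial. The statement that ${\rm j}_K$ dominates the colored Jones polynomials lifts as follows.

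\begin{corollary}\label{dom}
In $\Com^b(\U_m)$, the complex $J_K$ acts on each $\F^{(j)}\one_m$ by tensoring with $H_m(K)$. For $n,j\ge0$, the space $H_{n+2j}(K)$ is the homology of a complex with underlying bigraded space
\[
\bigoplus_{k=0}^{j}\ \qbin{j}{k}\qbin{n+j+k}{k}\,H_{n,k}(K).
\]
\end{corollary}

Thus the homologies for all even colors are assembled from the single sequence $H_{0,k}(K)$, and those for all odd colors from $H_{1,k}(K)$.

Let us say what is not proved here. We treat knots only, and we do not construct a categorical $R$-matrix. The half-braiding is defined on 1-morphisms of $\U$, not on complexes of them, and its construction involves choices. The following statements remain open.

\begin{conjecture}
{\rm (Comparison)} Up to regrading, $H_m(K)$ is the reduced version of the colored Khovanov homology of \cite{CK}.

\smallskip
{\rm (Uniqueness)} The half-braiding can be chosen so that the isomorphism class of the pair $(J_K,\kappa)$ is a knot invariant.
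\end{conjecture}

\subsection{Strategy of the proof of Theorem \ref{main}}
We avoid the $R$-matrix by reconstructing $J_K$ from the cables of $K$. The module $V_1^{\otimes N}$ is categorified by a category $\M_N$ of singular Soergel bimodules. On it $\U$ acts from the left, and the category $\SB_N$ of Soergel bimodules acts from the right. We first let tangles act.

\begin{theorem}\label{tangle}
Every framed tangle $T$ with $N$ lower and $N'$ upper endpoints gives a functor $\Phi_T\colon D(\M_N)\to D(\M_{N'})$ commuting with $\U$. It is well defined up to isomorphism and compatible with composition. Braids act by Rouquier complexes, and on Euler characteristics $\Phi_T$ is given by the Kauffman bracket.
\end{theorem}

Now view $K$ as a long knot, and let $K^N$ be its $N$-cable along the framing.

\begin{theorem}\label{cable}
The functor $\Phi=\Phi_{K^N}$ preserves $\Com^b(\M_N)$. There are isomorphisms $\Phi(XY)\cong\Phi(X)Y$, natural in $X$ and in $Y\in\SB_N$, which are compatible with tensor products in $Y$ and with the action of $\U$. Such isomorphisms also exist for $Y\in\Com^b(\SB_N)$.
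\end{theorem}

A descent argument then shows that $\Phi$ determines a central complex in the $N$th flag 2-category. Sliding a cap along $K$ shows that the complexes for $N$ and $N-2$ are compatible, and $J_K$ is their limit.

Tangle functors on categorifications of $V_1^{\otimes N}$ go back to \cite{BFK,Str,Web1,Web2}, and Theorem \ref{tangle} is an equivariant version of that construction, with one polynomial variable on each strand. The variables are essential here: without them, Soergel bimodules do not act on the side of the tangles. The corresponding braid action appears in \cite{KLSY}. Our cap functor is an analogue of the Enright--Shelton equivalence \cite{ES}. Lemma \ref{top} combines ideas of Soergel \cite{Soe} and Rouquier \cite{Rou2}.

Section 2 collects preliminaries, and Section 3 constructs the cap functors. Theorems \ref{tangle} and \ref{cable} are proved in Sections 4 and 5. In Section 6 we define $J_K$ and prove its centrality, and in Section 7 we prove the remaining statements. Two formal lemmas are placed in the Appendix.

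\section{General facts}

\subsection{Definitions and conventions}
We work over $\C$. Internal gradings take values in $\frac12\Z$. The shift $\la1\ra$ raises degrees by one and has class $q$, and $[1]$ moves a complex one step to the left. By $\Hom$ we mean the graded space of all homogeneous maps, while isomorphisms have degree zero. Our categories of bimodules and their bounded homotopy categories are Krull--Schmidt. Hence we can \emph{cancel}: if $X^{\oplus\rho}\cong Y^{\oplus\rho}$ for a non-zero graded multiplicity $\rho$, then $X\cong Y$.

Let $R=R_N=\C[z_1,\dots,z_N]$ with $\deg z_j=2$, and let $\Lambda_N\subset R$ be the ring of symmetric polynomials. For a composition $\lambda$ of $N$, let $R^\lambda$ be the ring of invariants of the corresponding parabolic subgroup. We refer to \cite{Soe,Wil} for ordinary and singular Soergel bimodules, and we write tensor products by juxtaposition. Put $B_i=R\otimes_{R^{s_i}}R\la-1\ra$ and
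\[
T_i=\bigl(B_i\to R\la-1\ra\bigr)\la-\tfrac12\ra,\qquad
T_i^{-1}=\bigl(R\la1\ra\to B_i\bigr)\la\tfrac12\ra,
\]
with $B_i$ in homological degree zero. These Rouquier complexes are mutually inverse and satisfy the braid relations \cite{Rou1}. Multiplication by $z_j$ on one side of $T_i^{\pm1}$ is homotopic to multiplication by $s_i(z_j)$ on the other. We also have
\begin{equation}\label{slide}
B_iT_i^{\pm1}\simeq B_i\la\pm\tfrac12\ra,\qquad
B_tT_s^\epsilon T_t^\epsilon\simeq T_s^\epsilon T_t^\epsilon B_s\quad(|s-t|=1,\ \epsilon=\pm1).
\end{equation}

We will use the following complex, placed in degrees $-3,\dots,0$ (compare \cite{Hog}):
\[
L_i=\bigl(R\la4\ra\longrightarrow B_i\la3\ra\xrightarrow{\ z_i\otimes1-1\otimes z_i\ }B_i\la1\ra\longrightarrow R\bigr).
\]
The first map sends $1$ to $z_i\otimes1-1\otimes z_{i+1}$, and the last map is multiplication. This is an exact complex of bimodules which are free on each side. Hence $B_iL_i$ and $L_iB_i$ are contractible. The last three terms form a complex homotopy equivalent to $T_i^2\la3\ra[2]$. Thus $L_i$ is a shifted cone of the map $R\la1\ra\to T_i^2$, which is unique up to a scalar. The inclusion $R\to L_i$ of the last term is also unique up to a scalar in $\Com^b(\SB_N)$.

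\subsection{The flag 2-categories}\label{flag}
Let $\A_N$ be the 2-category of singular Soergel bimodules between the rings $R^{(c,d)}$ with $c+d=N$. We identify $(c,d)$ with the weight $n=d-c$. The two alphabets of $R^{(c,d)}$ are denoted by $A$ and $A'$, so that $|A|=c$ and $|A'|=d$.

Lauda \cite{Lau2} constructed a 2-functor $\Gamma_N\colon\U\to\A_N$ with
\[
\E\one_n\mapsto R^{(c-1,1,d)}\la1-c\ra,\qquad \F\one_n\mapsto R^{(c,1,d-1)}\la1-d\ra .
\]
A dot acts as the middle variable. The generating series of the bubbles goes to
\begin{equation}\label{bubble}
\prod_{a\in A}(1-a\xi)\Big/\prod_{a'\in A'}(1-a'\xi)
\end{equation}
or to its inverse, according to the orientation.

\begin{lem}\label{flaglem}
Every bimodule map $\Gamma_N(u)\to\Gamma_N(u')$ is a $\Lambda_N$-linear combination of images of 2-morphisms. There is a 2-functor $p\colon\A_N\to\A_{N-2}$ such that $p\Gamma_N=\Gamma_{N-2}$ and $p(f)=f(z_1,\dots,z_{N-2},0,0)$ for $f\in\Lambda_N$.
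\end{lem}

\begin{proof}
Let the source of $u$ be $n\ge0$; the other case is symmetric. By adjunction, $\Hom(u,u')$ is a sum of shifts of the spaces $\Hom(\one_n,\Y_{n,k})$, hence of the spaces $\End(\E^{(k)}\one_n)$. This reduction commutes with every $\Gamma_N$.

In $\U$, the ring $\End(\E^{(k)}\one_n)$ is generated by bubbles and symmetric polynomials in dots \cite{KLMS}. In $\A_N$ it is $R^{(c-k,k,d)}$. By \eqref{bubble}, the bubbles give the differences of the power sums of $A$ and $A'$, while $\Lambda_N$ gives their sums. This proves the first claim.

Setting one variable in each of the two outer alphabets to zero gives a map $R^{(c-k,k,d)}\to R^{(c-k-1,k,d-1)}$, where the target is zero if $c=k$. This map respects dots and bubbles and acts on $\Lambda_N$ as stated. So $p$ is well defined on the image of $\Gamma_N$.

By the first claim, $\Gamma_N$ sends an indecomposable 1-morphism to an indecomposable one or to zero. Comparing supports with the classification in \cite{Wil} shows that all indecomposable 1-morphisms of $\A_N$ arise in this way.
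\end{proof}

Let $\U_N$ be obtained from $\A_N$ by killing the elements of $\Lambda_N$ of positive degree. It is a quotient of $\U$, and the reduction above identifies it with the 2-category $\mathbf{Flag}_N$ of \cite{Lau1,BL}. An object of $\hCom(\U)(n,n')$ is a sequence $X_N\in\Com^b(\U_N(n,n'))$, for $N\equiv n \pmod 2$, together with isomorphisms $p(X_N)\cong X_{N-2}$. Morphisms are compatible sequences.

The 1-morphism $\Y_{n,k}$ is non-zero in $\U_N$ exactly when $|n|+2k\le N$. Apart from multiples of identities, all homogeneous maps between the $\Y_{n,k}$ have positive degree \cite{Lau1}. So $p$ takes minimal complexes to minimal complexes. Therefore the multiplicity space of $\Y_{n,k}$ in the minimal form of $X_N$ is the same for all $N\ge|n|+2k$.

\subsection{The categories $\M_N$}
Let $\M_N^c$ be the category of singular Soergel $(R^{(c,d)},R)$-bimodules, placed in weight $N-2c$, and put $\M_N=\bigoplus_c\M_N^c$. The ring $\Lambda_N$ acts in the same way on both sides. So $\M^c_N$ is a full subcategory of graded $\Lambda_c\otimes R$-modules, where $\Lambda_c$ consists of the symmetric polynomials in $A$. In these terms
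\[
\E X=\Lambda_{c-1}[x]\otimes_{\Lambda_c}X\la1-c\ra .
\]
For a finite set $y$ of variables, $\M_N[y]$ denotes the category of modules $X[y]=X\otimes\C[y]$ with $X\in\M_N$. We need the following standard facts \cite{Soe,Wil}.

\smallskip
(S1) Up to shift, the indecomposable objects $b_w$ of $\M_N^c$ are indexed by the sequences $w\in\{0,1\}^N$ with $c$ ones. We normalize them to be self-dual under $\Hom_R(-,R)$. This duality commutes with $\E$.

(S2) The object $b_w$ is a summand of some $XB_i$ if and only if $(w_i,w_{i+1})\ne(1,0)$. In this case $b_wB_i\cong b_w\la1\ra\oplus b_w\la-1\ra$. Let $\I_i$ be the additive subcategory generated by the shifts of these $b_w$. It is stable under $\U$. By \eqref{slide} and cancellation, $XT_i^{\pm1}\simeq X\la\pm\frac12\ra$ for $X\in\I_i$. Note that every $b_w$ lies in $\I_i$ or in $\I_{i+1}$.

(S3) Define $\iota\colon\M^c_{N-1}\to\M^c_N$ by $\iota X=X[z_N]$. Then $\Hom(\iota X,\iota Y)=\Hom(X,Y)[z_N]$. A \emph{word} is an object obtained from $\C\in\M_0$ by applying $\iota$ and $\F$. Each $b_w$ is a summand of a shifted word, because $w$ is the maximal element in the support of $\F^{w_N}\iota\cdots\F^{w_1}\iota(\C)$.

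(S4) For $\lambda=(c,d)$ and $w=1^c0^d$, the object $b_w$ is $R$ itself, with $A=\{z_1,\dots,z_c\}$. We denote it by $P_\lambda$. For $c=1$ the indecomposable objects are
\[
b_j=R[x]/(\pi_j)\la1-j\ra,\qquad \pi_j=(x-z_1)\cdots(x-z_j),\qquad 1\le j\le N,
\]
and $b_jB_j\cong b_{j-1}\oplus b_{j+1}$, where $b_0=0$.

\subsection{Kernels}
A \emph{module} over $\M_N$ is a contravariant graded linear functor to graded vector spaces, and $D(\M_N)$ is the derived category of modules. We identify $X\in\M_N$ with the projective module $\Hom(-,X)$. Then $\Com^b(\M_N)$ is the subcategory of perfect complexes. Forgetting $y$ turns $X[y]$ into a projective module. A functor $u$ with left adjoint $u^L$ acts on modules by the exact functor $(uZ)(X)=Z(u^LX)$. This applies to the 1-morphisms of $\U$ and to Soergel bimodules.

All our functors between derived categories are derived tensor products with complexes of bimodules, called \emph{kernels}. Truncating a kernel gives the following principle, which we use to extend isomorphisms from objects to complexes.

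\smallskip
(K) Suppose that a kernel sends every object of the source category to a complex with cohomology only in degree zero. Then the kernel is determined, up to isomorphism, by the resulting functor to modules.

\subsection{Equivariant functors}
Fix $m\ge0$ and a graded polynomial ring $S=R_m[y]$. Let $\N_S$ be the sum over $c$ of the categories of graded modules over $R^{(c,m-c)}\otimes_{\Lambda_m}S$. The 2-category $\U$ acts on $\N_S$, and $\M_m[y]$ is a full subcategory of it. Let $v\in\N_S$ be the module $S$ in weight $m$.

A graded linear functor $\Psi\colon\M_N\to\N_S$ is \emph{equivariant} if it comes with isomorphisms $\Psi(uX)\cong u\Psi(X)$ that are natural in $u\in\U$ and $X$ and compatible with composition. Its \emph{top part} is its restriction to weight $m$.

\begin{lem}\label{top}
Taking the top part is an equivalence between
\begin{itemize}
\item equivariant functors $\M_N\to\N_S$, and
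\item graded linear functors $\tau$ from the weight $m$ part of $\M_N$ to $S$-modules, such that $\tau(\F X)=0$ for all $X$ and every bubble acts on $\tau(X)$ by the same element of $S$ as on $v$.
\end{itemize}
The functor with top part $\tau$ sends an object $X$ of weight $m-2c$ to $\tau(\E^{(c)}X)$, with $\Lambda_c$ acting through the dots.
\end{lem}

\begin{proof}
The objects $uv$, for $u\in\U\one_m$, are free modules, and $\F^{(c)}v$ is free of rank one. So $\N_S$ is the category of modules over the full subcategory formed by the $uv$. We claim that
\[
\Hom(uv,u'v)=\bigl(\Hom(u,u')/I\bigr)\otimes_{\End(\one_m)}S ,
\]
where $I$ consists of the 2-morphisms that factor through some $u''\E\one_m$. By adjunction we may assume $u=\one_m$, and then that $u'=\Y_{m,k}$. Both sides vanish for $k>0$ and equal $S$ for $k=0$.

Given $\tau$, let $\Psi(X)$ be the module $uv\mapsto\tau(u^RX)$, where $u^R$ is the right adjoint of $u$. The mate of an element of $I$ factors through a shift of $\F u''^R$. So the claim and the two conditions on $\tau$ show that $\Psi(X)$ is well defined. Equivariance is the identity
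\[
\Psi(u'X)(uv)=\tau(u^Ru'X)=\Psi(X)(u'^Luv)=(u'\Psi(X))(uv).
\]
Conversely, an equivariant $\Psi$ satisfies $\Hom(uv,\Psi X)=\Hom(v,\Psi(u^RX))$. So $\Psi$ is recovered from its top part, and the same holds for equivariant natural transformations.
\end{proof}

\section{The cap functors}

\subsection{Definition}
Fix $1\le i<N$. We identify $S=R/(z_i-z_{i+1})$ with $R_{N-2}[z]$, where $z$ is the common image of $z_i$ and $z_{i+1}$ and the other variables keep their order. For $X\in\M_N^1$ put
\begin{equation}\label{tau}
\tau_i(X)=\frac{\ker\pi_i}{\ker\pi_{i-1}+(x-z_{i+1})\ker\pi_{i+1}}\,\la i-1\ra ,
\end{equation}
where the kernels are taken in $X$ and $\pi_0=1$. Then $\tau_i(b_j)=0$ for $j\ne i$, and $\tau_i(b_i)=S$ with $x$ acting as $z$.

The image of $\F$ in $\M_N^1$ consists of sums of shifts of $b_N$, so $\tau_i$ kills it. On $\tau_i(b_i)$ the series \eqref{bubble} equals $\prod_{j\ne i,i+1}(1-z_j\xi)^{-1}$, which is its value on $v$. By Lemma \ref{top} with $m=N-2$, we obtain an equivariant $R$-linear functor
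\[
\capf_i\colon\M_N\to\N_S,\qquad \capf_i(X)=\tau_i(\E^{(c-1)}X)\quad\text{for }X\in\M_N^c .
\]
It has the following properties.

\smallskip
(C1) It kills $\I_i$, since $\E$ preserves $\I_i$ and $\tau_i$ kills it.

(C2) We have $\capf_i(XY)\cong\capf_i(X)Y$, naturally, when $Y$ is an external product of Soergel bimodules on the strands $<i$ and on the strands $>i+1$. Indeed, $Y$ is free as a left module and commutes with the polynomials in \eqref{tau}. For the same reason $\capf_1(\iota X)\cong\iota\capf_1(X)$ when $X\in\M_{N-1}$ and $N\ge3$.

(C3) For $c,d\ge1$ we have $\capf_c(P_{(c,d)})\cong P_{(c-1,d-1)}[z]$, because $\E^{(c-1)}P_{(c,d)}=b_c$.

\begin{thm}\label{capthm}
\begin{enumerate}
\item The functor $\capf_i$ takes values in $\M_{N-2}[z]$ and is essentially surjective.
\item For $X,Y\in\M_N$, the complex $\Hom(X,YL_i)$ has cohomology only in degree zero, and $\capf_i$ identifies this cohomology with $\Hom(\capf_iX,\capf_iY)$.
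\item For $t=s+1$ and $\epsilon=\pm1$ there is a natural isomorphism $\capf_t(X)\cong\capf_s(XT_s^\epsilon T_t^\epsilon)$.
\end{enumerate}
\end{thm}

Multiplication $YB_i\la1\ra\to Y$ is the counit of the adjunction between induction and restriction. Hence $H^0\Hom(X,YL_i)$ is $\Hom(X,Y)$ modulo the maps that factor through $\I_i$. So (1) and (2) imply that $\capf_i$ induces an equivalence
\begin{equation}\label{ESeq}
\M_N/\I_i\ \cong\ \M_{N-2}[z].
\end{equation}

\subsection{Proof of Theorem \ref{capthm} for $i=1$}
If $X$ or $Y$ lies in $\I_1$, then $\Hom(X,YL_1)$ is acyclic, because $B_1L_1$ and $L_1B_1$ are contractible and $B_1$ is self-adjoint. So (2) holds in this case.

Let $N=2$. The only indecomposable object outside $\I_1$ is $b_1$, and $\capf_1(b_1)=\C[z]$. We have $b_1B_1=b_2$, and $\Hom(b_1,b_2)$ is the free $R$-module generated by $x-z_2$. Up to signs and shifts, $\Hom(b_1,b_1L_1)$ is the complex
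\[
R\xrightarrow{\ 1\ }R\xrightarrow{\ 0\ }R\xrightarrow{\ z_1-z_2\ }R .
\]
This proves (1) and (2) for $N=2$.

Let $N>2$. By (S3) it suffices to consider words. Since $\capf_1$ commutes with $\F$ and $\iota$, it takes words to objects of $\M_{N-2}[z]$. Every word in $\M_{N-2}[z]$ is an image: start from $b_1\in\M_2$ instead of $\C\in\M_0$.

We prove (2) for words $X,Y\in\M_N^c$ by induction on $N+c$. Suppose $X=\F X'$. By adjunction and equivariance, the statement for $(X,Y)$ is equivalent to the statement for $(X',\E Y)$, which has smaller $c$. The case $Y=\F Y'$ is handled by the other adjunction. Otherwise $X=\iota X'$ and $Y=\iota Y'$. Then, by (S3) and (C2), the map in (2) is obtained from the one for $(X',Y')$ by tensoring with $\C[z_N]$. This proves (2).

In particular $\capf_1$ is full. Idempotents lift along surjections of finite-dimensional algebras, so all summands of words are images. This proves (1).

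\subsection{The inductive step}
Assume (1) and (2) for $i=s$, and let $t=s+1$. Put $\Psi(X)=\capf_s(XT_s^\epsilon T_t^\epsilon)$. If $X\in\I_t$, then $\Psi(X)\simeq0$ by \eqref{slide} and (C1). If $X\in\I_s$, then $XT_s^\epsilon\simeq X\la\epsilon/2\ra$ and $\capf_s(X)=0$, so that
\begin{equation}\label{PsiB}
\Psi(X)\simeq\capf_s(XB_t).
\end{equation}
By (S2), $\Psi$ is therefore an equivariant functor with values in $\M_{N-2}[z]$.

Its top part kills $b_j$ for $j\neq t$, and by (S4) it sends $b_t$ to $\tau_s(b_s\oplus b_{t+1})=S$. The endomorphisms $z_s,z_{s+1},z_{s+2}$ of $X$ are homotopic on $XT_s^\epsilon T_t^\epsilon$ to right multiplication by $z_{s+2},z_s,z_{s+1}$. Hence $R$ acts on $\Psi(b_t)$ exactly as on $\tau_t(b_t)$. The ring $\End(b_t)$ is generated by $R$ and $x-z_t$, and the latter factors through $b_{t-1}$. So the top part of $\Psi$ is $\tau_t$, and Lemma \ref{top} gives $\Psi\cong\capf_t$. This proves (3), and shows that $\capf_t$ takes values in $\M_{N-2}[z]$.

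By (K), statement (3) also holds for complexes. It can thus be rewritten as $\capf_s(X)\cong\capf_t(XT_t^\epsilon T_s^\epsilon)$. Arguing as for \eqref{PsiB}, we obtain
\begin{equation}\label{swap}
\capf_s(Y)\cong\capf_t(YB_s)\quad(Y\in\I_t),\qquad \capf_t(Y)\cong\capf_s(YB_t)\quad(Y\in\I_s).
\end{equation}
The first formula and (S2) show that $\capf_t$ is essentially surjective.

Put $Z=T_sT_t$. Conjugation by $Z$ carries $T_t$ to $T_s$. By the uniqueness statements in Section 2.1, we have $L_tZ\simeq ZL_s$, compatibly with the inclusions of $R$ up to a non-zero scalar. Statement (2) for $s$ extends to bounded complexes. Hence we get quasi-isomorphisms
\[
\Hom(X,YL_t)\simeq\Hom(XZ,YZL_s)\simeq\Hom\bigl(\capf_s(XZ),\capf_s(YZ)\bigr).
\]
Their composite restricts on $\Hom(X,Y)$ to a non-zero multiple of the map induced by $\Psi\cong\capf_t$. This proves (2) for $t$. \qed

\subsection{Composites of caps}
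\begin{cor}\label{composite}
Let $C\colon\M_N\to\M_{N-2g}[y]$ be a composite of $g$ caps, and put $S=R_{N-2g}[y]$. Exactly one indecomposable $b_w\in\M_N^g$ is not killed by $C$, and $C(b_w)=S$. Up to equivariant isomorphism, $C$ is determined by $w$ and the surjection $R\to S$.
\end{cor}

\begin{proof}
By \eqref{ESeq}, $\capf_i$ sends the objects $b_w\notin\I_i$ bijectively to objects $b_{w'}[z]\la a\ra$. We check that $a=0$. The graded rank of $\capf_i(b_w)$ over $R_{N-2}[z]$ is the graded multiplicity of $b_i$ in $\E^{(c-1)}b_w$. By (S1), this multiplicity and the graded rank of $b_{w'}$ are both invariant under $q\mapsto q^{-1}$. So $a=0$.

The category $\M^0_{N-2g}$ has one indecomposable object, which gives the first claim. By \eqref{ESeq}, the top part of $C$ is $\Hom(b_w,-)$ modulo the maps that factor through other indecomposable objects. Its $S$-module structure is determined by $R\to S$. Now apply Lemma \ref{top}.
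\end{proof}

\section{Proof of Theorem \ref{tangle}}

\subsection{The elementary functors}
To a positive or negative crossing we assign right multiplication by $T_i^{\pm1}$. To a cap we assign the derived functor of $\capf_i$, with $z$ forgotten. To a cup we assign the exact functor given on modules by
\[
\cupf_i(Z)(X)=Z[z](\capf_iX),
\]
followed by the shift $\la-1\ra[-1]$. Here $Z[z]=Z\otimes\C[z]$ is regarded as a module over $\M_{N-2}[z]$. The cup functor is equivariant because $\capf_i$ commutes with $u^L$ for all $u\in\U$. In the same way, every isomorphism between cap functors that is linear in their variables $z$ yields an adjoint isomorphism between cup functors.

By Theorem \ref{capthm}, for $P\in\M_{N-2}$ there is $Y\in\M_N$ with $\capf_iY\cong P[z]$, and then
\begin{equation}\label{cupres}
\cupf_i(P)\simeq YL_i\la-1\ra[-1].
\end{equation}
In particular, cups preserve perfect complexes.

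We check the moves that relate sliced diagrams of isotopic framed tangles \cite{FY,Oht}. The second and third Reidemeister moves hold for Rouquier complexes. A strand passes over or under a cap by Theorem \ref{capthm}(3), and over or under a cup by adjunction. It remains to treat distant pieces, zigzags and curls.

\subsection{Exchange of distant pieces}
Distant crossings commute. A crossing commutes with a distant cap by (C2), and with a distant cup by adjunction.

Take two disjoint caps, at positions $i$ and $j\ge i+2$. By (C1) and (C2), their composite in either order kills $\I_i$ and $\I_j$. The only $b_w\in\M_N^2$ outside these subcategories has its ones in the positions $i$ and $j$. So the two composites agree by Corollary \ref{composite}. By adjunction, distant cups commute as well.

Now take a cup at position $i$ and a disjoint cap at position $j$; we suppress the renumbering of strands. Let $\capf_iY\cong P[z]$. By (C2), $\capf_j(YL_i)\cong\capf_j(Y)L_i$. By Theorem \ref{capthm}(2), this is a resolution of the module
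\[
X\mapsto\Hom(\capf_iX,\capf_i\capf_jY)\cong\Hom\bigl(\capf_iX,(\capf_jP)[z]\bigr).
\]
So $\capf_j\cupf_i(P)\cong\cupf_i\capf_j(P)$. This is natural in $P$, since morphisms of $P$ lift to $Y$. By (K), the kernels are isomorphic.

\subsection{Zigzags}
Let $t=s+1$ and $P\in\M_{N-2}$. Choose $Y$ with $\capf_sY\cong P[z]$ and with no summands in $\I_s$. Then $Y\in\I_t$, so $\capf_t(Y)=0$. Hence $\capf_t(YL_s)$ is the two-term complex
\[
\capf_t(YB_s)\la3\ra\longrightarrow\capf_t(YB_s)\la1\ra
\]
in degrees $-2$ and $-1$. Its differential is induced by the endomorphism $z_s$ of $Y$ minus right multiplication by $z_s$ on $YB_s$.

By \eqref{swap}, $\capf_t(YB_s)\cong P[z]$. This isomorphism is built from maps natural in $Y$ and from $YT_t\simeq Y\la\frac12\ra$, and the latter commutes with $z_s$. So the endomorphism $z_s$ of $Y$ becomes $z$. Right multiplication by $z_s$ becomes the $s$th variable $z'$ of $R_{N-2}$. The differential is therefore $z-z'$, which is injective with cokernel $P$. By \eqref{cupres},
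\[
\capf_t\cupf_s(P)\simeq P .
\]

Thus $\capf_t\cupf_s$ is an equivariant endofunctor of $\M_{N-2}$. It is $R_{N-2}$-linear. Indeed, $z'$ acts on $\cupf_s(P)$ as $z_{s+2}$, the cup identifies $z_s$ with $z_{s+1}$, and the cap identifies $z_{s+1}$ with $z_{s+2}$. So its top part is the identity. By Lemma \ref{top} and (K), $\capf_t\cupf_s\cong\mathrm{id}$.

The same argument gives $\capf_s\cupf_t\cong\mathrm{id}$. One uses the second formula in \eqref{swap} and writes the middle differential of $L_t$ as $1\otimes z_{t+1}-z_{t+1}\otimes1$.

\subsection{Curls}
By (C1), $\cupf_i(Z)B_i=0$. So $T_i^{\mp1}$ acts on $\cupf_i(Z)$ as the shift $\la\pm\frac32\ra[\pm1]$. By Theorem \ref{capthm}(3) and the zigzag relation,
\[
\capf_s\bigl(\cupf_s(Z)T_t^{\pm1}\bigr)\cong\capf_t\bigl(\cupf_s(Z)T_s^{\mp1}\bigr)\cong Z\la\pm\tfrac32\ra[\pm1],
\]
and likewise with $s$ and $t$ exchanged. So a curl acts by a shift that depends only on its sign, and opposite curls cancel. This completes the proof of invariance.

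\subsection{The Kauffman bracket}
Consider bounded complexes with terms $\bigoplus_wb_w\otimes U_w$, where the graded spaces $U_w$ are bounded below and finite-dimensional in each degree. They have Euler characteristics in $K_0(\M_N)$ with coefficients in $\Z((q^{1/2}))$. The elementary functors preserve this class of complexes and act linearly on Euler characteristics.

We have $[L_i]=q(1-q^2)(q+q^{-1}-[B_i])$, and forgetting $z$ contributes the factor $(1-q^2)^{-1}$. So \eqref{cupres} gives
\[
[\cupf_i\capf_i]=[B_i]-q-q^{-1},\qquad [\capf_i\cupf_i]=-q^{-1}\,\frac{1-q^4}{1-q^2}=-q-q^{-1}.
\]
It follows that $[T_i^{\pm1}]=q^{\pm1/2}+q^{\mp1/2}[\cupf_i\capf_i]$. These are the Kauffman relations. \qed

\section{Proof of Theorem \ref{cable}}

Write $K$, with the blackboard framing, as the partial closure of a braid on $\ell$ strands whose first $\ell-1$ strands are closed on the left. Put $g=(\ell-1)N$, and let $\beta\in\Com^b(\SB_{g+N})$ be the Rouquier complex of the cabled braid. Let
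\[
C=\capf_1\capf_2\cdots\capf_g\colon\M_{2g+N}\to\M_N[y_1,\dots,y_g]
\]
be the functor of $g$ nested caps, and let $C^\dagger$ be the functor of $g$ nested cups. For $Z\in\Com^b(\SB_{g+N})$, acting on the last $g+N$ strands, put
\[
\Tr(Z)(X)=C\bigl(C^\dagger(X)Z\bigr),
\]
with the variables $y$ forgotten. Then $\Phi=\Tr(\beta)$.

\subsection{Sliding through nested caps}
In this subsection $W\in\SB_g$ acts on the strands $g+1,\dots,2g$, and $Y\in\SB_N$ acts on the last $N$ strands. Let $W^\vee$ be obtained from $W$ by exchanging the two sides and reversing the order of the variables. It acts on the strands $1,\dots,g$.

\begin{lem}\label{nested}
After forgetting $y$, there are equivariant isomorphisms
\begin{align*}
C(XW)&\cong C(XW^\vee), & C(XY)&\cong C(X)Y,\\
C^\dagger(X)W&\cong C^\dagger(X)W^\vee, & C^\dagger(X)Y&\cong C^\dagger(XY).
\end{align*}
They are natural in all arguments, and compatible with tensor products and with each other.
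\end{lem}

\begin{proof}
Put $R=R_{2g+N}$ and $S=R/(z_j-z_{2g+1-j}:j\le g)=R_N[y]$. By (C3), the indecomposable object of $\M^g_{2g+N}$ that survives under $C$ is $P=P_{(g,g+N)}$. For $X\in\M^g_{2g+N}$ consider the costalk and the stalk
\[
X^!=\Hom(P,X)\subset X,\qquad X^*=(X\otimes_{\Lambda_g\otimes R}P)/\text{torsion}.
\]
The stalk is a free $R$-module \cite[\S6]{Soe}, and its dual is $\Hom(X,P)$. We claim that the top part of $C$ is
\begin{equation}\label{image}
X\longmapsto\operatorname{im}\bigl(X^!\otimes_RS\to X^*\otimes_RS\bigr).
\end{equation}
For $X=P$ the image is $S$. Let $X$ be any other indecomposable object. Every composite $P\to X\to P$ is killed by $C$, so it lies in the kernel of $R\to S$. These composites are the matrix entries of $X^!\to X^*$, so the image vanishes. Both functors are $R$-linear and $\End(P)=R$, and the claim follows.

The bimodules $W$, $W^\vee$ and $Y$ are free on each side and commute with the symmetric polynomials in $z_1,\dots,z_g$. So tensoring with them commutes with $X\mapsto X^!$ and $X\mapsto X^*$. For every $R$-module $Z$ there is a canonical isomorphism
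\[
(ZW)\otimes_RS\cong(ZW^\vee)\otimes_RS .
\]
Indeed, both sides are obtained from $Z\otimes_\C W$ by identifying the second $g$ variables of $Z$ with the left variables of $W$, and the first $g$ variables, in reverse order, with the right variables of $W$. This isomorphism is linear over $S_0=R_N\otimes\Lambda_g\subset S$, where $\Lambda_g$ now consists of the symmetric polynomials in $y$. Similarly, $(ZY)\otimes_RS=(Z\otimes_RS)Y$.

These identifications are natural, and compatible with tensor products and with each other. By \eqref{image} they give isomorphisms of top parts. Lemma \ref{top}, applied over $S_0$, gives the first line of the lemma with all its compatibilities.

Up to shift, $C^\dagger(Z)$ is the module $X\mapsto Z[y](CX)$. Since $\C[y]$ is a Frobenius extension of $\Lambda_g$, this is also a shift of the module $X\mapsto(Z\otimes\Lambda_g)(CX)$, where $CX$ is regarded as an object over $S_0$. So the $S_0$-linear isomorphisms of the first line pass to $C^\dagger$ by adjunction.

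Here we use that the left and right duals of $W$ are canonically isomorphic, compatibly with tensor products. Both are the same shift of $\Hom_{\Lambda_g}(W,\Lambda_g)$. Hence duality commutes with $W\mapsto W^\vee$, and we obtain the second line.
\end{proof}

The isomorphisms of Lemma \ref{nested} are natural isomorphisms of additive or exact functors, so they extend termwise to complexes. Since $W^\vee$ and $Z$ act on disjoint strands, we get
\begin{equation}\label{trace}
\Tr(ZW)\cong C\bigl(C^\dagger(-)ZW^\vee\bigr)=C\bigl(C^\dagger(-)W^\vee Z\bigr)\cong\Tr(WZ).
\end{equation}

\subsection{Sliding through the braid}
Divide the strands of $\beta$ into $\ell$ blocks of size $N$, and let $\sigma$ be the permutation of the blocks. Write $Y^{[a]}$ for $Y\in\SB_N$ acting on the $a$th block. There are isomorphisms
\begin{equation}\label{braidslide}
Y^{[a]}\beta\cong\beta\,Y^{[\sigma(a)]}
\end{equation}
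in $\Com^b(\SB_{\ell N})$, which are natural and compatible with tensor products of bimodules in all blocks. This is known \cite{SW}, and we recall the reason.

Let $Y'$ be an external product of $\ell$ Soergel bimodules. By \eqref{slide}, $\beta^{-1}Y'\beta$ is homotopy equivalent to a Soergel bimodule in degree zero. So it is canonically isomorphic to its zeroth cohomology. The complex $\beta$ is quasi-isomorphic to a shifted permutation bimodule. Hence this cohomology is canonically $Y'$ with its blocks permuted. By (K), the isomorphism \eqref{braidslide} extends to complexes $Y$.

\subsection{Sliding along the knot}
Since $K$ is a knot, $\sigma$ is an $\ell$-cycle. Using \eqref{braidslide} and \eqref{trace} alternately, we get
\begin{multline}\label{chain}
\Phi(XY)\cong\Tr(Y^{[\ell]}\beta)(X)\cong\Tr(\beta Y^{[\sigma(\ell)]})(X)\cong\Tr(Y^{[\sigma(\ell)]}\beta)(X)\cong\cdots\\
\cdots\cong\Tr(\beta Y^{[\ell]})(X)\cong\Phi(X)Y .
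\end{multline}
Every step is natural and equivariant, and exists also for complexes $Y$.

Consider a product $YY'$. Each step for $YY'$ is that step for $Y'$ followed by that step for $Y$. A step for $Y$ commutes with any later step for $Y'$. For two steps of the same kind this is the compatibility with tensor products in different blocks. For steps of different kinds it follows from Lemma \ref{nested} and the naturality of \eqref{trace} in $Z$. So we may perform all the steps for $Y'$ first, which shows that \eqref{chain} is compatible with tensor products.

Apply naturality to $Y=R$ and its endomorphism $z_j$. We find that
\begin{equation}\label{linear}
\Phi(z_j|_X)=z_j|_{\Phi(X)} .
\end{equation}
The chain \eqref{chain} visits every block. So each variable $y_i$ also acts on $\Phi(X)$, as an endomorphism in $D(\M_N)$, in the same way as one of the $z_j$.

\subsection{Finiteness}
Let $X\in\M_N$. The complex $C^\dagger(X)\beta$ is perfect, so $\Phi(X)$ is a bounded complex over $\M_N[y]$. Tensor it with the simple $\M_N$-module attached to $b_w$. The result is a bounded complex of finitely generated free $\C[y]$-modules. The $z_j$ act on it by zero, hence the $y_i$ act by zero on its homology. So the homology is finite-dimensional.

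This homology is the multiplicity space of $b_w$ in the minimal complex of projective modules that represents $\Phi(X)$. Therefore $\Phi(X)$ is perfect. \qed

\section{Definition of $J_K$ and proof of the centrality}

\subsection{The complexes $J^{(N)}$}
By Theorem \ref{cable} and Lemma \ref{descent} in the Appendix, there are complexes $J^{(N)}\one_\lambda\in\Com^b(\A_N(\lambda,\lambda))$ which admit a half-braiding and satisfy
\begin{equation}\label{defJ}
\Phi_{K^N}(P_\lambda)\cong J^{(N)}P_\lambda .
\end{equation}
Restricting the right action from $R$ to $R^\lambda$ turns $J^{(N)}P_\lambda$ into $(J^{(N)}\one_\lambda)^{\oplus\rho}$, where $\rho$ is the graded rank of $R$ over $R^\lambda$. By cancellation, \eqref{defJ} determines $J^{(N)}\one_\lambda$ up to isomorphism. By Theorem \ref{tangle}, this isomorphism class depends only on $K$.

\begin{prop}\label{stab}
We have $p(J^{(N)})\cong J^{(N-2)}$.
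\end{prop}

\begin{proof}
Let $\lambda=(c,d)$ with $c,d\ge1$, and put $\lambda'=(c-1,d-1)$. A cap joining two adjacent strands at the top of $K^N$ can be pulled along the knot to the bottom. So Theorem \ref{tangle} gives
\[
\capf_c\Phi_{K^N}\cong\Phi_{K^{N-2}}\capf_c .
\]
We evaluate both sides on the cone of $z_c\colon P_\lambda\la2\ra\to P_\lambda$.

By (C3), $\capf_c$ takes this cone to $P_{\lambda'}$. So the right side gives $J^{(N-2)}P_{\lambda'}$.

By \eqref{linear}, the left side gives the cone of $z$ on $\capf_c(J^{(N)}P_\lambda)$, that is, the specialization of this complex at $z=0$. The functor $\capf_c$ is equivariant and $R$-linear. By Lemma \ref{flaglem}, the differential of $J^{(N)}$ is a $\Lambda_N$-linear combination of 2-morphisms of $\U$. So this specialization is $p(J^{(N)})P_{\lambda'}$.

Hence $p(J^{(N)})P_{\lambda'}\cong J^{(N-2)}P_{\lambda'}$. Restrict to $R^{\lambda'}$ and cancel.
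\end{proof}

\subsection{The inverse limit}
Choose isomorphisms as in Proposition \ref{stab} and pass to the quotients $\U_N$. This defines $J_K\one_n\in\hCom(\U)(n,n)$.

The choices do not matter, because two objects of $\hCom(\U)$ that are isomorphic at every level are isomorphic. To see this, note that the isomorphisms at level $N$, paired with their inverses, form a non-empty affine variety. The functor $p$ gives regular maps between these varieties, and Lemma \ref{compact} provides a compatible sequence.

\subsection{Proof of Theorem \ref{main} (Centrality)}
A half-braiding at level $N$ is determined by the finitely many maps $\kappa_{\E\one_n}$ and $\kappa_{\F\one_n}$. These maps and their inverses lie in finite-dimensional vector spaces. Naturality with respect to the generating 2-morphisms of $\U$ is a system of polynomial equations on them, and it passes to direct summands. So the half-braidings at level $N$ form an affine variety, which is non-empty by Section 6.1.

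The 2-functor $p$ commutes with the 2-functors from $\U$. Hence it maps the variety at level $N$ to the one at level $N-2$. Lemma \ref{compact} gives a compatible sequence, which is a half-braiding on $J_K$. \qed

\section{Proof of the remaining statements}

\subsection{Proof of Corollary \ref{dom}}
In $\U_m$, the only indecomposable 1-morphism from $m$ to itself is $\one_m$, up to shift, and $\End(\one_m)=\C$. So $J_K\one_m\cong H_m(K)\otimes\one_m$ in $\Com^b(\U_m)$. By centrality,
\begin{equation}\label{action}
J_K\F^{(j)}\one_m\cong\F^{(j)}J_K\one_m\cong H_m(K)\otimes\F^{(j)}\one_m .
\end{equation}

Let $n=m-2j\ge0$. The minimal form of $J_K\one_n$ in $\U_m$ has underlying object $\bigoplus_{k\le j}H_{n,k}(K)\otimes\Y_{n,k}$. Moreover, in $\U_m$,
\[
\Y_{n,k}\F^{(j)}\one_m\cong\qbin jk\qbin{n+j+k}{k}\F^{(j)}\one_m .
\]
Apply to \eqref{action} the additive functor that takes the multiplicity space of $\F^{(j)}\one_m$. \qed

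\subsection{Proof of Theorem \ref{main} (Euler characteristic)}
By \eqref{action}, the Euler characteristic of $J_K$ acts on $V_m$ by the scalar $\chi(H_m(K))$. By \eqref{defJ} for $\lambda=(0,m)$, this is the scalar by which $\Phi_{K^m}$ acts on $K_0(\M_m^0)$.

Every cap kills $\M^0_m$. By Theorem \ref{tangle}, the scalar is therefore the coefficient of the identity tangle in the Kauffman bracket of $K^m$. Equivalently, it is the bracket of $K$ colored by the $m$th Jones--Wenzl projector, divided by that of the $0$-framed unknot. This is $(-1)^{mf}$ times the eigenvalue of ${\rm j}_K$ on $V_m$; see \cite{Oht}.

The element $[\Y_{n,k}]$ acts on the weight $n$ space of $V_{|n|+2j}$ by zero if $j<k$, and by a non-zero scalar if $j=k$. So a sum of the form \eqref{expansion} is determined by its action on the $V_m$ with $m\equiv n\pmod2$. The claim follows. \qed

\subsection{Proof of Theorem \ref{main} (Multiplicativity)}
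For the $0$-framed unknot, $\Phi$ is the identity. In general $\Phi_{(K\#K')^N}\cong\Phi_{K^N}\Phi_{K'^N}$.

Write $J$ and $J'$ for the complexes of $K$ and $K'$ at level $N$ and weight $\lambda$, and put $P=P_\lambda$ and $\Phi=\Phi_{K^N}$. Let
\[
Y=R\otimes_{R^\lambda}J'\otimes_{R^\lambda}R\in\Com^b(\SB_N).
\]
Then $PY\cong(J'P)^{\oplus\rho}$, with $\rho$ as in Section 6.1. By the last statement of Theorem \ref{cable},
\[
\Phi(J'P)^{\oplus\rho}\cong\Phi(PY)\cong\Phi(P)Y\cong JPY\cong(JJ'P)^{\oplus\rho}.
\]
By cancellation, the complex of $K\#K'$ at level $N$ is $JJ'$. Section 6.2 gives the isomorphism in the limit. \qed

\subsection{Proof of Theorem \ref{main} (Framing)}
The $N$-cable of a positive curl is the full twist braid $\Delta^2$ with one positive curl on each strand. By Section 4.4, $\Phi(X)\cong X\Delta^2\la3N/2\ra[N]$.

We use two standard properties of Rickard complexes \cite[\S2]{HRW}: a trivalent vertex slides through a crossing, and twisting its two legs only causes a shift. They give $P_\lambda\Delta^2\simeq\Theta^2P_\lambda$ up to a shift. Hence $J^{(N)}\one_n$ is a shift of $\Theta^2\one_n$.

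Both complexes are compatible with $p$, and a non-zero bounded complex is not isomorphic to a non-trivial shift of itself. So the shift is independent of $N$, and Section 6.2 completes the proof. \qed

\section{Appendix}

\subsection{Descent}
\begin{lem}\label{descent}
Let $\Phi$ be a graded linear endofunctor of $\Com^b(\M_N)$. Suppose that it comes with natural isomorphisms $\Phi(uX)\cong u\Phi(X)$ for $u\in\U$, and $\Phi(XY)\cong\Phi(X)Y$ for $Y\in\SB_N$, compatible with composition and with each other. Then there are complexes $J\one_\lambda\in\Com^b(\A_N(\lambda,\lambda))$ with $\Phi(P_\lambda)\cong JP_\lambda$, and they admit a half-braiding.
\end{lem}

\begin{proof}
Consider the functor
\[
G_\lambda\colon\Com^b(\A_N\one_\lambda)\to\Com^b(\M_N),\qquad a\mapsto aP_\lambda=a\otimes_{R^\lambda}R .
\]
Its right adjoint is restriction. The associated comonad is right multiplication by the coalgebra $D_\lambda=R\otimes_{R^\lambda}R\in\SB_N$.

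An $R^\lambda$-linear retraction $\varpi_\lambda\colon R\to R^\lambda$ splits the unit of this adjunction naturally, and the source of $G_\lambda$ is idempotent complete. By separable descent \cite{Bal}, $G_\lambda$ is then an equivalence onto the category of $D_\lambda$-comodules in $\Com^b(\M_N)$. The functor $\Phi$ commutes with the comonad. So it lifts to an endofunctor $\Phi_\lambda$ of $\Com^b(\A_N\one_\lambda)$ with $G_\lambda\Phi_\lambda\cong\Phi G_\lambda$. Since the two structures on $\Phi$ are compatible, $\Phi_\lambda(ua)\cong u\Phi_\lambda(a)$.

Let $u\colon\lambda\to\mu$ be a 1-morphism, and put $\tilde u=R\otimes_{R^\mu}u\otimes_{R^\lambda}R\in\SB_N$. For $a\in\Com^b(\A_N\one_\mu)$, the object $G_\lambda(au)$ is the image of the idempotent
\[
G_\mu(a)\,\tilde u\longrightarrow G_\mu(a)\,D_\mu\tilde u\longrightarrow G_\mu(a)\,\tilde u .
\]
Here the first map is the coaction. The second applies $\varpi_\mu$ to the second factor of
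\[
D_\mu\tilde u=R\otimes_{R^\mu}R\otimes_{R^\mu}u\otimes_{R^\lambda}R .
\]
The $D_\lambda$-coaction on the image comes from that on $\tilde u$.

This description involves only the coaction on $G_\mu(a)$ and morphisms of $\SB_N$, so it is preserved by $\Phi$. We obtain isomorphisms $\Phi_\lambda(au)\cong\Phi_\mu(a)u$, natural in $a$ and $u$. They are compatible with composition, because $G(auu')$ is the image of the product of the two commuting idempotents on $G(a)\tilde u\tilde u'$. They are also compatible with the left action of $\U$.

Now put $J\one_\lambda=\Phi_\lambda(\one_\lambda)$. The half-braiding is the composite $uJ\one_\lambda\cong\Phi_\lambda(u)\cong J\one_\mu u$.
\end{proof}

\subsection{Inverse limits of varieties}
\begin{lem}\label{compact}
The inverse limit of a sequence of non-empty affine varieties over $\C$ and regular maps is non-empty.
\end{lem}

\begin{proof}
The direct limit of the coordinate rings is a non-zero algebra of countable dimension. Its quotient by a maximal ideal is a field of countable dimension over $\C$, hence equal to $\C$. This gives a compatible sequence of points.
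\end{proof}

\end{document}
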